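# Exact Envy-Free Division with Three Intervals per Agent

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cake can always be divided without envy so that each agent gets one interval, but for three or more agents no finite Robertson–Webb protocol finds such a division. The known finite protocols get around this by cutting the cake into many fragments. We show that this is unnecessary. For any number $n$ of agents who value every interval positively, we give a finite protocol for a complete, exactly envy-free allocation in which each agent receives at most *three intervals*. For arbitrary additive valuations, a finite protocol needs fewer than $8n$ cuts and a bounded one needs $O(n^2)$ cuts. For fixed $n$, an $\epsilon$-envy-free allocation with at most $12n$ cuts can be found with $O(\log(1/\epsilon))$ queries. Finally, for a mixture of cake and indivisible goods, we show that an EFM allocation with one interval per agent exists for all continuous monotone valuations.

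## 1 Introduction

Fair division asks how a resource should be shared by agents who value its parts differently. For a divisible resource, or *cake*, the central criterion is *envy-freeness (EF)*: no agent should prefer another agent's share to her own. Results on EF are of two kinds.

Results of the first kind give simple shares. There is always an EF allocation in which every agent receives a single interval [Stromquist, 1980; Woodall, 1980; Su, 1999]. However, no finite protocol finds one for three or more agents, even if all densities are positive [Stromquist, 2008].

Results of the second kind give protocols. A finite protocol is due to Brams and Taylor [1995], a bounded one to Aziz and Mackenzie [2016], and polynomial ones to Mackenzie and Suzuki [2026a] and Aziz [2026]. These protocols assemble each share from many fragments, which are of little use when the cake is land or time.

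The same tension appears for *mixed goods*. Bei et al. [2021] defined envy-freeness for mixed goods (EFM) and proved that it can always be met. Their algorithm calls a perfect-partition oracle $O(n^3)$ times, and this oracle both fragments the cake and has no finite implementation. They asked for finite protocols, and for approximate ones with logarithmic dependence on the error. One would like such protocols to return usable shares. Yet even with no indivisible goods, it has to our knowledge been unknown whether a finite protocol can keep the number of intervals per agent bounded, even on average.

Two natural approaches fail. One is to find an approximate connected division and repair it. Each repair leaves a remainder, and dividing the remainder adds further intervals. The other is to search finer and finer grids for an allocation whose envy constraints all hold strictly. No such allocation exists when two agents are identical, and finitely many queries cannot confirm that they are.

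### 1.1 Our Results

In Section 3 we prove our main result. For positive valuations, **a finite protocol finds a complete, exactly EF allocation with at most three intervals per agent**. By Stromquist's theorem, the best possible number is therefore two or three. Two of the three intervals can be confined to an arbitrarily short initial segment of the cake.

The proof uses two intervals per agent to remove every cycle of indifferences, except those among agents who agree exactly on a small region. The third interval is taken from that region and serves as money for such agents.

In Section 4 we allow arbitrary additive valuations and give a finite protocol with fewer than $8n$ cuts. This is optimal up to a constant factor. The key step turns any disagreement among $k$ agents into a problem for at most $k/2$ of them, at a cost of $O(k)$ cuts.

In Section 5 we bound the number of queries. For fixed $n$, we find an $\epsilon$-EF allocation with at most $12n$ cuts using $O(\log(1/\epsilon))$ queries. With $n-1$ cuts and $n\ge7$, in contrast, $\Omega(\epsilon^{-1/3})$ queries are necessary [Mackenzie and Suzuki, 2026b]. We also give a bounded exact protocol with $O(n^2)$ cuts.

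In Section 6 we return to mixed goods. We prove that EFM allocations exist with one interval per agent, using neither perfect partitions nor additivity. The three-interval protocol extends to mixed goods when the cake is valuable enough.

These results concern the shape of the output. We give no query bound for the finite protocols, and the dependence on $n$ of the query bounds in Section 5 is not explicit.

### 1.2 Related Work

For connected shares, approximate EF takes polylogarithmically many queries for up to five agents [Hollender and Rubinstein, 2025; Filos-Ratsikas et al., 2026; Mackenzie and Suzuki, 2026b], and $O(n/\epsilon)$ queries in general [Brânzei and Nisan, 2022]. Exact EF with connected shares is attainable if cake may be discarded [Segal-Halevi et al., 2016]. Our allocations are complete.

For unrestricted shares, the recent protocols of Ye and Bai [2026], Psomas [2026], Mackenzie and Suzuki [2026a] and Aziz [2026] aim at few queries. The last uses $O(n^6\log n)$. We are not aware of a linear or quadratic bound on the cuts of any of them.

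We reuse several known ideas.

- Safe subgroups are the dominated groups of Brams and Taylor [1995] and Aziz and Mackenzie [2016]. They resemble the addable sets of Bei et al. [2021].
- Lemma 2.1(a) is the secretive-agent theorem [Woodall, 1980; Asada et al., 2018].
- Lemma 2.2 is a standard fact about envy-free payments [Alkan et al., 1991; Halpern and Shah, 2019].
- Lemma 2.3 is the trimming step of Aziz and Mackenzie, in the form used by Psomas and by Aziz. Buffers that protect a piece from trimming, and exchanges that create an advantage, also come from that line of work.

## 2 Preliminaries

Let $N=\{1,\dots,n\}$ be the set of agents, with $n\ge2$, and let $C=[0,1]$ be the cake. Agent $i$ has a nonatomic probability measure $u_i$ on $C$. It is *positive* if every nondegenerate interval has positive value. We write $F_i(x)=u_i([0,x])$, and we write $u(J)$ and $F(x)$ for the vectors of all agents' values.

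A *piece* is a finite union of intervals, with endpoints ignored. An *allocation* $(A_1,\dots,A_n)$ partitions $C$ into pieces. A *partial* allocation may leave a *remainder*. An allocation is *$\epsilon$-EF* if $u_i(A_i)\ge u_i(A_j)-\epsilon$ for all $i,j$, and *EF* if this holds with $\epsilon=0$. It *uses $c$ cuts* if $c$ points split $C$ into intervals that each lie in one bundle. Marks made in answer to queries count only if they are boundaries in the output.

In the Robertson–Webb model [Robertson and Webb, 1998], a protocol may ask an agent to evaluate an interval, or to mark where an interval with a given left end reaches a given value. A protocol is *finite* if it stops on every instance. It is *bounded* if its number of queries is bounded by a function of $n$.

We often glue the intervals of a piece together in some order and treat the result as a new cake. The *$q$-grid* of a cake consists of the points where, for some agent, the preceding part is worth a multiple of $2^{-q}$ of that cake.

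For positive valuations, $x\mapsto\frac1n\sum_iF_i(x)$ is a homeomorphism. In proofs we use it as the coordinate. Each $F_i$ is then $n$-Lipschitz, and the $q$-grid has mesh at most $2^{-q}$. Our protocols depend only on the order of points, so this change does not affect them.

Given values $w_{ij}$ of agents $i$ for bundles $j$, a *favorite* of $i$ is a bundle that maximizes $w_{ij}$. The *favorite graph* joins each agent to her favorites. Its perfect matchings are exactly the EF assignments.

**Lemma 2.1.** *Let $w_{ij}$, for $i,j\le k$, be continuous functions on $\Delta=\{x\in\mathbb R^k_{\ge0}:\sum_jx_j=1\}$.*

*(a) Suppose $j$ is never a favorite when $x_j=0$. Then at some $x$ the favorite graph is connected and has a perfect matching.*

*(b) Without this assumption, there are $x$ and a permutation $\sigma$ such that $w_{i\sigma(i)}(x)\ge w_{ij}(x)$ whenever $j=i$ or $x_j>0$.*

*Proof.* Fix any set of agents, and consider pairs $(x,Z)$, where $Z$ is a row-stochastic matrix with one row for each of these agents. Map $(x,Z)$ to all pairs $(x',Z')$ such that $x'$ is supported on the columns of $Z$ with least sum and $Z'$ is supported on the favorites at $x$. Kakutani's theorem gives a fixed point.

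(a) Use the first $k-1$ agents. If some $x_j=0$, the least column sum is zero, and then all column sums are zero, which is impossible. So all column sums equal $(k-1)/k$.

Hence, for every nonempty proper set $S$ of bundles, more than $|S|-1$ of these agents have a favorite in $S$. By Hall's theorem, they can be matched after agent $k$ takes a favorite. The graph is connected, since otherwise some set $S$ and its complement would need $k$ distinct neighbors among $k-1$ agents.

(b) For $y\in\Delta$, let $x(y)\in\Delta$ have coordinates proportional to $\max(0,y_j-\frac1{2k})$. Fix $K>\max w-\min w$. Define $w'_{ij}(y)$ by subtracting $K\max(0,1-2ky_j)$ from $w_{ij}(x(y))$ when $i\ne j$, and nothing when $i=j$. Take a fixed point for $w'$ with all $k$ agents.

If $y_j=0$, only agent $j$ can have $j$ as a favorite, so column $j$ has sum at most 1. If $y_j>0$, its sum is least, so it is again at most 1. Thus $Z$ is doubly stochastic, and its support contains a permutation $\sigma$. Now $w_{i\sigma(i)}\ge w'_{i\sigma(i)}\ge w'_{ij}$, and $w'_{ij}=w_{ij}$ whenever $j=i$ or $x_j(y)>0$. ∎

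A *subsidy vector* for a $k\times k$ matrix $w$ is a vector $p\ge0$ such that the values $w_{ij}+p_j$ admit an EF assignment. One exists by duality for the assignment problem. It is *minimal* if it minimizes $\sum_jp_j$.

**Lemma 2.2.** *If some assignment has envy at most $\epsilon$ under $w$, then all entries of a minimal subsidy vector are at most $k\epsilon$.*

*Proof.* The case $\epsilon=0$ is clear. Otherwise, suppose an entry exceeds $k\epsilon$. Then for some $\xi\ge0$, no entry lies in $(\xi,\xi+\epsilon]$ and $S=\{j:p_j>\xi+\epsilon\}$ is nonempty. The agents originally assigned to $S$ have all their favorites in $S$, so they occupy $S$ in the EF assignment. Lowering $p$ slightly on $S$ keeps that assignment EF, contradicting minimality. ∎

**Lemma 2.3 (Trimming).** *Suppose $k$ agents have positive valuations, and $P_1,\dots,P_k$ are disjoint ordered pieces. A bounded protocol finds suffixes $Y_j\subseteq P_j$ and an EF assignment of them with the following property. For every nonempty set $S$ of shortened pieces, some agent holding a piece outside $S$ has a favorite in $S$. In particular, some piece is not shortened.*

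*Proof.* The tuples of suffixes that admit an EF assignment form a nonempty compact set. Take one of greatest total length, and suppose $S$ violates the property.

Apply Lemma 2.1(b) to the holders of $S$, where $x$ extends each $Y_j$ with $j\in S$ by length $hx_j$, for a small $h>0$. These agents become weakly better off and envy no extended piece. The other agents strictly preferred their own pieces to those in $S$, and still do. This gives a longer EF tuple, a contradiction.

The property lets us order the pieces, with the whole ones first, so that each shortened piece has the same value as an earlier piece for some agent. Such a description determines the suffixes by successive cut queries. The protocol tries all of the finitely many descriptions and tests each. ∎

## 3 Three Intervals: A Finite Protocol

In this section valuations are positive. For use in Section 6, we let bundle $j$ carry a fixed set $M_j$ of indivisible goods, whose value adds to that of its cake. We assume $u_i(M_j)<1/n$ for all $i,j$. For cake alone, take $M_j=\emptyset$.

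**Plans.** A *plan* splits $C$ at grid points into intervals and distributes them as follows. Each bundle $j$ receives two intervals, possibly empty, which together with $M_j$ form its *core*. The agents and bundles are partitioned into *groups*, each with equally many agents and bundles. Each group receives one further nondegenerate interval, its *purse*.

### 3.1 The Algorithm

The protocol treats each purse as money for its group, and then checks whether this worked.

> **Algorithm 1.** For $q=1,2,\dots$, query the $q$-grid and try every plan on it:
>
> 1. For each group $K$ with purse $J$, let $w_{ij}$ be agent $i$'s value for core $j$ divided by $u_i(J)$. Compute a minimal subsidy vector $p$, with mean $\bar p$. Set $\varphi_j=1/|K|+p_j-\bar p$. Skip the plan if some $\varphi_j<0$.
> 2. Let one agent of $K$ cut $J$ into intervals worth the fractions $\varphi_j$ of $J$ to her. Add these intervals to the corresponding cores.
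> 3. Let all agents evaluate all bundles. If there is an EF assignment, return it.

### 3.2 Analysis

**Theorem 3.1.** *For any number of agents with positive valuations, Algorithm 1 stops after finitely many queries. It returns a complete EF allocation in which every agent has at most three intervals.*

**Correctness.** Every candidate is complete and has at most three intervals per bundle, and Step 3 verifies EF. It remains to show that some plan succeeds.

**Termination.** Choose $\eta>0$ so small that
$$u_i([\eta,1])/n>u_i([0,\eta])+u_i(M_j)\quad\text{for all }i,j. \tag{1}$$

For an interval $I$, let $V(I)\subseteq\mathbb R^n$ be the span of the vectors $u(J)$ over all intervals $J\subseteq I$. Choose a nondegenerate interval $R\subseteq(0,\eta)$ that minimizes $\dim V(R)$. Put $V=V(R)$ and $\lambda=u(R)$. By minimality,
$$V(I)=V\quad\text{for every nondegenerate interval }I\subseteq R. \tag{2}$$
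Call agents $i,i'$ *alike* if $d_i/\lambda_i=d_{i'}/\lambda_{i'}$ for all $d\in V$. Equivalently, their valuations are proportional on $R$.

Take points $y_1<\dots<y_n$ in the interior of $R$, a number $z\ge0$ with $y_n+z\in R$, and points $y_n+z\le x_1\le\dots\le x_{n-1}\le1$. Define
$$B_j(y,z,x)=M_j\cup[y_{j-1},y_j]\cup[x_{j-1},x_j],$$
where $y_0=0$, $x_0=y_n+z$ and $x_n=1$. The interval $[y_n,y_n+z]$ is left over for the purses.

By (1), a bundle with $x_{j-1}=x_j$ is never a favorite. Lemma 2.1(a) therefore gives, for every $(y,z)$, an $x$ whose favorite graph is connected and has a perfect matching.

The next lemma is the main step. It uses the fact that there are $n$ free points $y_j$ and only $n-1$ points $x_j$.

**Lemma 3.2.** *There are grid points $y_1<\dots<y_n$ in the interior of $R$ with the following property. For every $x$ such that the favorite graph of the bundles $B_j(y,0,x)$ is connected, any two perfect matchings of this graph assign each bundle to alike agents.*

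*Proof.* For $d\in\mathbb R^n$, let $T_jd$ be the $n\times n$ matrix with $d$ in column $j$, with $-d$ in column $j+1$ (modulo $n$), and with zeros elsewhere. The matrix of values $W_{ij}=u_i(B_j(y,0,x))$ satisfies
$$W=\sum_{j=1}^nT_jF(y_j)+W'(x),$$
where $W'$ is a Lipschitz function of $x\in[0,1]^{n-1}$ alone.

A *pattern* consists of:

- a spanning tree on the bundles, with each edge labelled by an agent;
- two bijections $\pi,\pi'$ from bundles to agents, such that $\pi(j)$ and $\pi'(j)$ are not alike for some $j$.

A pattern defines a linear map $L$ from matrices to $\mathbb R^n$. Each tree edge $\{j,l\}$ with label $i$ gives a coordinate $(W_{ij}-W_{il})/\lambda_i$. The last coordinate is
$$L_0(W)=\sum_j\left(\frac{W_{\pi(j)j}}{\lambda_{\pi(j)}}-\frac{W_{\pi'(j)j}}{\lambda_{\pi'(j)}}\right).$$

If the property fails at $(y,x)$, then $L(W)=0$ for some pattern. Indeed, connectivity supplies a tree of ties, and each agent has the same value in both matchings. There are finitely many patterns, and grid points are dense. So it suffices to show that, for a fixed pattern, the tuples $y$ with $L(W)=0$ for some $x$ form a nowhere dense set.

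Consider the multilinear function
$$D(d_1,\dots,d_n)=\det(LT_1d_1,\dots,LT_nd_n).$$
We claim that $D$ is not identically zero on $V^n$.

Each vector $LT_l\lambda$ has last coordinate zero. Its other coordinates are the differences of $\mathbf e_l-\mathbf e_{l+1}$ along the tree edges, where the $\mathbf e_l$ are the unit vectors. Any $n-1$ of the vectors $\mathbf e_l-\mathbf e_{l+1}$ form a basis of the zero-sum subspace, and taking differences along a spanning tree is injective on that subspace. Hence any $n-1$ of the vectors $LT_l\lambda$ are independent.

Put $d\in V$ in position $j$ and $\lambda$ in all other positions. Then $D$ is a nonzero multiple of
$$L_0(T_jd)=g_j(d)-g_{j+1}(d),\qquad\text{where}\quad g_j(d)=\frac{d_{\pi(j)}}{\lambda_{\pi(j)}}-\frac{d_{\pi'(j)}}{\lambda_{\pi'(j)}}.$$
If $D$ vanished on $V^n$, all the $g_j$ would agree on $V$. Their sum is zero because $\pi$ and $\pi'$ are bijections, so they would all vanish on $V$. Then $\pi(j)$ and $\pi'(j)$ would be alike for every $j$, contrary to the definition of a pattern. This proves the claim.

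Now let
$$\Phi(y)=\sum_jLT_jF(y_j),\qquad E=\{-LW'(x):x\in[0,1]^{n-1}\}.$$
The set $E\subseteq\mathbb R^n$ is compact. It has measure zero, being a Lipschitz image of an $(n-1)$-dimensional cube. The tuples in question lie in the closed set $\Phi^{-1}(E)$.

Suppose this set contains a box $I_1\times\dots\times I_n$ of nondegenerate subintervals of $R$. By (2), the claim and multilinearity, there are intervals $J_j\subseteq I_j$ with $D(u(J_1),\dots,u(J_n))\ne0$. Column $j$ of the Jacobian of $\Phi$ depends only on $y_j$, so Fubini's theorem gives
$$\int_{J_1\times\dots\times J_n}\det\nabla\Phi(y)\,dy=D(u(J_1),\dots,u(J_n))\ne0.$$
But by the area formula [Evans and Gariepy, 1992], a Lipschitz map from a box in $\mathbb R^n$ into a null subset of $\mathbb R^n$ has zero Jacobian determinant almost everywhere. This is a contradiction. ∎

**Lemma 3.3.** *Some plan succeeds.*

*Proof.* Fix $y$ from Lemma 3.2. Let $z$ tend to zero through positive values for which $y_n+z$ is a grid point. For each $z$, choose $x(z)$ whose favorite graph is connected and has a perfect matching. Pass to a subsequence on which this graph is constant and $x(z)$ converges to some $x^*$. Rename the agents so that the matching gives bundle $i$ to agent $i$.

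*Groups.* The favorite graph at $(y,0,x^*)$ contains the constant graph, so it is connected and contains this matching. Draw an arc $i\to j$ if bundle $j$ is a favorite of agent $i$ at this limit. Let $K_1,\dots,K_s$ be the strongly connected components, ordered so that arcs between components go from lower to higher index.

An arc inside a component lies on a cycle, and rotating that cycle gives a second perfect matching. By Lemma 3.2, all agents in a component are alike. The components will be the groups.

*Purses.* Write $J=[y_n,y_n+z]$ and $B_j=B_j(y,z,x(z))$. Fix $z$ so small that
$$u_i(B_i)>u_i(B_j)+u_i(J)\quad\text{whenever }i\to j\text{ is not an arc}. \tag{3}$$
Split $J$ at grid points into nondegenerate intervals $J_1,\dots,J_s$ such that
$$u_i(J_a)/|K_a|>u_i(J_{a+1}\cup\dots\cup J_s)\quad\text{for all }i\in K_a. \tag{4}$$
This is possible by placing each successive cut close enough to the right end of $J$.

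For $i\in K_a$ and $j\in K_b$ with $a\ne b$, we then have
$$u_i(B_i)+u_i(J_a)/|K_a|>u_i(B_j)+u_i(J_b). \tag{5}$$
For $b<a$ this follows from (3). For $b>a$ it follows from (4) and $u_i(B_i)\ge u_i(B_j)$.

*Rounding.* Round $x(z)$ up to the $q$-grid, obtaining cores $B'_j$. For large $q$, these cores and the groups and purses above form a plan on the $q$-grid. As $q\to\infty$, the envy among the cores tends to zero. By Lemma 2.2, $\varphi_j\to1/|K_a|$ for each $j\in K_a$.

The agents of $K_a$ are alike and $J_a\subseteq R$. So each of them values the interval added to core $j$ at exactly the fraction $\varphi_j$ of $J_a$. The subsidy vector therefore gives an assignment with no envy inside $K_a$.

In this assignment, agent $i$ has value at least $u_i(B'_i)+\varphi_iu_i(J_a)$. A bundle $j\in K_b$ is worth at most $u_i(B'_j)+u_i(J_b)$ to her. By (5), for large $q$ there is no envy between groups either. ∎

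Theorem 3.1 follows from Lemma 3.3. Since $\eta$ may be arbitrarily small, the protocol can also be restricted to plans in which the purses and the first interval of every core lie in a prescribed initial segment.

## 4 Linearly Many Cuts: Arbitrary Valuations

Consider an EF partial allocation of a piece among a set $G$ of $k\ge2$ agents, with remainder $U$. A nonempty subgroup $G'$ is *safe* if
$$u_i(A_i)\ge u_i(A_j\cup U)\quad\text{for all }i\in G\setminus G'\text{ and }j\in G'.$$
Any EF allocation of $U$ among $G'$ then completes the partial allocation to an EF one. Likewise, an $\epsilon$-EF allocation of $U$ among $G'$ completes it to an $\epsilon$-EF one.

A *reduction* is an EF partial allocation together with a safe subgroup of size at most $k/2$. A complete EF allocation is trivially a reduction.

### 4.1 The Algorithm

A *kit* for a cake $U$ consists of:

- a partition of $G$ into two nonempty *sides*;
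- a partition of $U$, by fewer than $3k$ cuts, into ordered pieces $P_i$ for $i\in G$;
- suffixes $P_i=P_i^0\supseteq P_i^1\supseteq\dots\supseteq P_i^k$.

These must satisfy
$$u_i(P_i^t)>u_i(P_j^{t+1})\quad\text{for all }i,j\text{ and }0\le t<k, \tag{6}$$
$$u_i(P_i^k)>u_i(P_j)+\sum_lu_i(P_l\setminus P_l^k)\quad\text{for }i,j\text{ on opposite sides}. \tag{7}$$

> **Algorithm 2: Split$(G,U)$.** Query and evaluate the $q$-grid of $U$ for $q=1,2,\dots$, until there is a kit with all its endpoints on the grid. Apply Lemma 2.3 to its pieces. Return the resulting partial allocation and a smaller side.

### 4.2 Analysis

**Theorem 4.1.** *For arbitrary additive valuations, a finite protocol finds a complete EF allocation with fewer than $8n$ cuts.*

Say that the agents *$\gamma$-disagree* on $U$ if $|u_a(I)/u_a(U)-u_b(I)/u_b(U)|\ge\gamma$ for some agents $a,b$ and some interval $I$ of the glued cake $U$.

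**Lemma 4.2.** *Suppose $k$ agents with positive valuations $\gamma$-disagree on $U$, where $\gamma>0$. Then Split returns a reduction with fewer than $4k$ new cuts. Its number of queries on $U$ is bounded in terms of $k$ and $\gamma$.*

*Proof.* *A kit gives a reduction.* Let $Y_j$ be the trimmed pieces, and put $S_t=\{j:Y_j\subsetneq P_j^t\}$. These sets decrease with $t$, and $S_0\ne G$.

Suppose $S_k\ne\emptyset$. Then $S_t=S_{t+1}$ for some $t<k$. By (6), no agent $i\notin S_t$ has a favorite in $S_t$. These agents therefore hold all the pieces outside $S_t$, contradicting Lemma 2.3. Hence $Y_j\supseteq P_j^k$ for all $j$. By (7), every agent holds a piece from her own side, and both sides are safe. Trimming adds fewer than $k$ cuts.

*A kit exists.* Normalize $U$ to $[0,1]$, with $F_i(1)=1$ and $\sum_iF_i(x)=kx$. We show that every such profile in which some $F_a\ne F_b$ has a kit, whether or not it is positive. Write $f_i=F_i'$.

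Choose a finite set of interior points where all $F_i$ are differentiable. Include a point with $f_i>0$ for each $i$, a point with $f_a>f_b$, and a point with $f_b>f_a$. Give each chosen point $x$ the weight $\ell_x=1/(f_a(x)+f_b(x))$, or weight 1 if the denominator is zero.

Agent $a$ maximizes $\ell_xf_a(x)$ only at points where $f_a>f_b$, and the reverse holds for agent $b$. Perturb the weights slightly so that this remains true and every agent $i$ has a unique maximizer $x(i)$ of $\ell_xf_i(x)$. Let the sides be $\{i:x(i)=x(a)\}$ and its complement.

Put $\alpha_{ij}=\ell_{x(j)}f_i(x(j))$. Then $\alpha_{ii}>0$ and $\alpha_{ii}\ge\alpha_{ij}$, with strict inequality when $i,j$ are on opposite sides. Fix $\beta\in(0,1/k)$ such that $(1-k\beta-k^2\beta)\alpha_{ii}>\alpha_{ij}$ for all such opposite pairs.

For small $h>0$, give the agents with $x(i)=x$ consecutive intervals $Z_i$ of length $h\ell_x$, starting at $x$. Glue the rest of the cake together, and divide it into connected EF shares $X_i$ using Lemma 2.1(a). Let $P_i$ be $Z_i$ followed by $X_i$. Obtain $P_i^t$ by removing the first fraction $t\beta$ of the length of $Z_i$. By differentiability,
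$$u_i(P_j^t)=u_i(X_j)+h(1-t\beta)\alpha_{ij}+o(h).$$
Since $u_i(X_i)\ge u_i(X_j)$, both (6) and (7) hold for small $h$.

*The search is bounded.* The normalized profiles that $\gamma$-disagree form a closed family of $k$-Lipschitz maps, which is compact in the uniform norm. The inequalities (6) and (7) are strict, so a kit survives small changes to the profile and to its endpoints. By a finite subcover, there is $q_0(k,\gamma)$ such that every profile in the family has a kit that survives rounding down to its $q_0$-grid. ∎

The next lemma removes the positivity assumption from bounded protocols. All our protocols query only at given or previously returned points, and process the answers by arithmetic and comparisons. Their guarantees are weak linear inequalities among values.

**Lemma 4.3.** *A bounded protocol of this kind for positive valuations can be simulated for arbitrary valuations. The simulation has the same guarantee, uses no more cuts, and makes $O(n)$ times as many queries. This remains true if the input is promised to satisfy strict inequalities among the values of given intervals.*

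*Proof.* Work in the ordered field $\mathbb R(\iota)$, where $\iota$ is a positive infinitesimal. Maintain an ordered list of virtual points, mapped in weakly increasing order to real points. Each interval between consecutive virtual points has, for every agent, a positive virtual value that differs infinitesimally from its true value. Initially, add $\iota$ to the true values.

Answer evaluation queries with virtual values. Suppose a cut query for agent $i$ falls strictly inside a virtual interval, at virtual value $s$ from its left end. Ask her to cut the real interval at the real number infinitesimally close to $s$. Any other agent has true values $t,t'$ for the two parts and a virtual total $v$. Give her first part the virtual value $v(t+\iota)/(t+t'+2\iota)$, and give her second part the rest. This preserves the invariant.

Any finite part of the simulation compares finitely many rational functions of $\iota$. For every small enough real $\iota>0$, it is therefore a run on a positive, piecewise uniform instance that satisfies the promise. So the query bound holds, and the output inequalities hold for all such $\iota$. Letting $\iota\to0$ gives them for the true values. ∎

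*Proof of Theorem 4.1.* Start with $G=N$ and $U=C$. If nobody in $G$ values $U$, give it to any member. Otherwise, drop from $G$ the agents who do not value $U$, and let one remaining agent cut $U$ into $|G|$ equal parts. If all remaining agents find these parts equal, hand them out.

If they do not, we have found a disagreement strictly larger than a known $\gamma>0$. Lemmas 4.2 and 4.3 give a reduction, and we continue with its subgroup and remainder. The number of cuts is less than $4(n+n/2+n/4+\cdots)=8n$. ∎

## 5 Bounded Protocols

The protocol above has no query bound because a disagreement can be arbitrarily small. We now call Split only when the disagreement is large. Until then, we shrink the remainder by *moving* the existing boundaries, which creates no additional cuts. By Lemma 4.3 we may assume positive valuations.

### 5.1 The Algorithm

We describe one *stage*, which finds a reduction for $k\ge2$ agents. Glue their cake into a circle and fix one agent $r$. Set
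$$Q=16k^2,\qquad\theta=\frac1{512k^4Q},\qquad\gamma=\frac1m,\qquad\kappa=70k^3Q\gamma,$$
where $m$ is a multiple of $16k$ large enough that $\kappa\le\theta/4$.

**States.** A *state* divides the circle into arcs $U_1,Y_1,\dots,U_k,Y_k$, in this order, such that the $Y_j$ admit an EF assignment. The *gaps* $U_j$ form the remainder $U$, and we write $\lambda_i=u_i(U)>0$. The *size* of a part of $U$ is its value to $r$ divided by $\lambda_r$. A state is *even* if every gap has size within $1/(8k^2)$ of $1/k$.

A pair $(i,j)$ is *dead* if $\max_lu_i(Y_l)-u_i(Y_j)\ge2\lambda_i$, and *live* otherwise. The live pairs form a bipartite graph on agents and bundles.

**Test.** Whenever a state is formed, $r$ cuts the glued remainder into $km$ *cells* of equal size. All agents evaluate the intervals of $U$ whose ends are ends of cells or gaps. If one of these intervals shows a $\gamma$-disagreement, we run Split on $U$ and add each agent's new share to her bundle. This is a reduction, and the stage ends.

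Otherwise the state *passes*. Every agent $i$ then values each gap, and each run of consecutive cells, within $\gamma\lambda_i$ of $\lambda_i$ times its size. By taking complements, this includes runs that wrap around.

**Fill.** Measure positions in $U$ by size, starting from the beginning of $U_1$. Choose cell boundaries $b_j$ at positions in $[(j-\frac34)/k,(j-\frac14)/k]$. In an even state, $U_j$ covers the positions $[(j-\frac78)/k,(j-\frac18)/k]$, so $b_j\in U_j$. Let $P_j$ be the arc from $b_j$ to $b_{j+1}$, with indices modulo $k$. These arcs partition the circle, and $P_j\supseteq Y_j$.

**Reopen$(e)$.** Given numbers $e_i\ge0$, not all zero, remove from each $P_j$ the shortest prefix worth at least $Qe_i$ to every agent $i$. Apply Lemma 2.3 to what is left. All the removed cake forms the gaps of a new state, which we test.

> **Algorithm 3 (one stage).** Start with empty $Y_j$ and gaps of equal size, and test this state. Then repeat the following round.
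>
> 1. If the graph of live pairs is disconnected, return the current allocation and the agents of a smallest component.
> 2. *Equal phase.* Group the cells into $16k^2$ consecutive *blocks* of equal size. For each agent $i$, fix a best and a worst block, and let $\delta_i$ be the difference between their values to her. Fill with equally spaced block boundaries $b_j$, chosen so that none of these fixed blocks starts at a $b_j$. If all $\delta_i=0$, return this complete allocation. Otherwise call Reopen with $e_i=16k\delta_i$, obtaining $Y'_j$ and $\lambda'_i$.
> 3. *Exchange phase.* Perform the move given by Lemma 5.3 below. Let $p$ be its subsidy vector, with mean $\bar p$. Fill the new gaps at the positions $(j-\frac12)/k+\sum_{l<j}(p_l-\bar p)$, rounded down to cell boundaries. Call Reopen with $e_i=4\gamma\lambda'_i$.

In Step 2 there are $8k+1$ admissible offsets for the equally spaced boundaries. Each of the at most $2k$ fixed blocks excludes at most one, so a valid choice exists.

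For the $\epsilon$-EF version, omit Step 3. Stop the whole protocol after a Fill as soon as $\lambda_i\le\epsilon$ for all agents in the stage.

### 5.2 Analysis

**Theorem 5.1.** *For arbitrary additive valuations:*

*(a) For fixed $n$ and $0<\epsilon\le1/2$, a complete $\epsilon$-EF allocation with at most $12n$ cuts can be found with $O(\log(1/\epsilon))$ queries.*

*(b) A bounded protocol finds a complete EF allocation with at most $16n^2+12n$ cuts.*

Both versions maintain the following invariants.

> **A1.** Every round starts in an even state that has passed the test.
>
> **A2.** From one round to the next, each $Y_j$ grows by a subset of the old remainder, and each $\lambda_i$ at least halves.

**Lemma 5.2.** *Suppose the gaps are even and have passed the test. Suppose Fill gives arcs with an assignment in which agent $i$ has envy at most $e_i$, where $e_i\le32k\gamma\lambda_i$ and the $e_i$ are not all zero. Then Reopen$(e)$ is well defined. If its state passes, then:*

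*(a) the new state is even;*

*(b) $\lambda'_i\ge kQe_i$ for every agent $i$, and $\lambda'_a\le2kQe_a$ for some agent $a$;*

*(c) each new gap $U'_j$ is a part of $U_j$ that starts at $b_j$ and has size at most $1/(16k^2)$, and $\lambda'_i\le\kappa\lambda_i$ for all $i$.*

*Proof.* Let $I_j$ be the shortest run of cells that starts at $b_j$ and has size at least $(64k^2Q+1)\gamma$. Its size is at most $(64k^2Q+2)\gamma\le1/(16k^2)$, so $I_j\subseteq U_j$. Since the old state passed,
$$2kQe_i<u_i(I_j)\le\kappa\lambda_i/k\quad\text{for all }i. \tag{8}$$
In particular, the required prefixes exist. There are $k$ of them, so $\lambda'_i\ge kQe_i$.

Let $t_j$ be the size of $U'_j$ in the new state, and put $\tau=\max_iQe_i/\lambda'_i$. Since the new state passes, every $t_j\ge\tau-\gamma$. If trimming does not shorten piece $j$, then $U'_j$ is worth exactly $Qe_i$ to some agent $i$, so $t_j\le\tau+\gamma$.

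Put $\zeta=2\gamma+1/(kQ)$, and suppose some $t_j>\tau+\gamma+k\zeta$. Then for some $\xi\ge\tau+\gamma$, no $t_j$ lies in $(\xi,\xi+\zeta]$ and $S=\{j:t_j>\xi+\zeta\}$ is nonempty. Every piece in $S$ was shortened.

If agent $i$ was assigned an arc $l\notin S$ before Reopen, then for every $j\in S$,
$$u_i(Y'_l)-u_i(Y'_j)\ge-e_i+\lambda'_i(t_j-t_l-2\gamma)>0.$$
These agents have no favorite in $S$, so they hold all the pieces outside $S$. This contradicts Lemma 2.3.

All $t_j$ therefore lie in $[\tau-\gamma,\tau+\gamma+k\zeta]$. This interval has length $(2k+2)\gamma+1/Q\le1/(8k^2)$, and it contains their mean $1/k$. This proves (a). It also gives $\tau\ge1/(2k)$, which completes (b). By (b) and (8), $u_a(U'_j)<u_a(I_j)$. Hence $U'_j\subseteq I_j$, and (c) follows from (8). ∎

The lemma applies in Step 2. Each bundle gains $16k$ blocks, so agent $i$'s envy is at most $16k\delta_i$, and $\delta_i\le2\gamma\lambda_i$. By part (c), every block of $P_j$ other than the first is *intact*, meaning that it lies in $Y'_j$. In particular, the fixed best and worst blocks are intact.

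A *move* selects at most three of the bundles $Y'_j$, selects one intact block in each, and permutes these blocks cyclically. The circle is glued again so that each bundle remains an arc. The move also specifies a subsidy vector $p\in[0,1/(8k^2)]^k$ for the resulting matrix $w_{ij}=u_i(Y'_j)/\lambda'_i$. The *slack* of a pair $(i,j)$ is $\max_l(w_{il}+p_l)-(w_{ij}+p_j)$.

**Lemma 5.3.** *Let $H$ be the graph of live pairs at the start of the round. If Step 3 is reached, then some move, computable from the known values, gives a pair of $H$ slack at least $\theta$.*

*Proof.* The graph $H$ is connected, by Step 1. Suppose that none of the finitely many moves considered below has the stated property.

Let $\pi(j)$ be the holder of $Y'_j$ in an EF assignment. A pair outside $H$ had an advantage of at least $2\lambda_i$ and has lost at most $\lambda_i$. Before any move, its slack is therefore at least $\lambda_i/\lambda'_i\ge1$. In particular, $\pi$ is a perfect matching of $H$.

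*Every pair of $H$ lies in a perfect matching of $H$.* Draw an arc $j\to l$ when $(\pi(j),l)\in H$. Suppose this arc is on no cycle, and let $S$ be the set of bundles from which $j$ can be reached. Then $l\notin S$, and no arc enters $S$. Exchange no blocks, and put $p=\theta$ on $S$ and $p=0$ elsewhere. The assignment $\pi$ stays EF, and $(\pi(j),l)$ gets slack at least $\theta$, a contradiction.

*Exchanges barely distinguish the matchings.* A permutation of blocks changes each entry in row $i$ by at most $\delta_i/\lambda'_i\le1/(16k^2Q)$. By Lemma 2.2, a minimal subsidy vector completes it to a move. All pairs of $H$ then have slack less than $\theta$. So any two perfect matchings of $H$ differ in total $w$-weight by less than $k\theta$. The same holds when no blocks are exchanged.

Fix a perfect matching $\pi'$ of $H$. For a block $X$, put
$$g_j(X)=\frac{u_{\pi(j)}(X)}{\lambda'_{\pi(j)}}-\frac{u_{\pi'(j)}(X)}{\lambda'_{\pi'(j)}},\qquad\text{so that}\quad\sum_jg_j(X)=0.$$
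Choose one intact block $X_j$ in each bundle, and put $D_{jl}=g_j(X_l)-g_j(X_j)$. Comparing exchanges of two and three blocks with no exchange gives
$$|D_{jh}+D_{hj}|<2k\theta,\qquad|D_{jl}+D_{lh}+D_{hj}|<2k\theta$$
for all $j,l,h$, including repeated indices. Subtracting,
$$|g_j(X_l)-g_j(X_h)+D_{lh}|<4k\theta.$$
Averaging over $j$ gives $|D_{lh}|<4k\theta$, and hence $|g_j(X_l)-g_j(X_h)|<8k\theta$. Two blocks in the same bundle can be compared through a block in another bundle. Thus $|g_j(X)-g_j(X')|<16k\theta$ for any two intact blocks.

*Contradiction.* Let $a$ be the agent from Lemma 5.2(b), and let $X,X'$ be her fixed best and worst blocks. Put $\Delta_i=(u_i(X)-u_i(X'))/\lambda'_i$. The two preceding steps show that $|\Delta_i-\Delta_{\pi(j)}|<16k\theta$ for every $(i,j)\in H$. Since $H$ is connected, $|\Delta_a-\Delta_r|<16k^2\theta$. But $\Delta_r=0$, whereas
$$\Delta_a=\frac{\delta_a}{\lambda'_a}\ge\frac1{32k^2Q}=16k^2\theta.\qquad∎$$

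**Lemma 5.4.** *Invariants A1 and A2 hold. In the exact version, every completed round increases the number of dead pairs.*

*Proof.* In Step 3, the chosen positions differ from $(j-\frac12)/k$ by at most $1/(8k)+\gamma/k\le1/(4k)$, so they are admissible. After Fill, $u_i(P_j)/\lambda'_i$ is within $2\gamma$ of $w_{ij}+p_j+1/k-\bar p$. Some assignment therefore has envy at most $4\gamma\lambda'_i$, and Lemma 5.2 applies again. Moves affect only cake in the old remainder. Both invariants now follow from Lemma 5.2(a) and (c).

By A2, a dead pair keeps an advantage of at least the old $\lambda_i$, so it stays dead. Let $\lambda''_i\le\kappa\lambda'_i$ be the value of the remainder at the end of the round. The pair supplied by Lemma 5.3 ends the round with an advantage of at least
$$(\theta-4\gamma)\lambda'_i-\lambda''_i\ge3\kappa\lambda'_i-\lambda''_i\ge2\lambda''_i.$$
It has therefore become dead. ∎

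*Proof of Theorem 5.1.*

**Correctness.** Each agent forms a live pair with her own bundle. So in Step 1, a smallest component has at most $k/2$ agents, and every outside agent forms a dead pair with each of its bundles. The component is therefore safe. If all $\delta_i=0$ in Step 2, every agent values all the additions equally, so the allocation is EF. A failed test also gives a reduction. In the approximate version, the last Fill creates envy at most $\lambda_i\le\epsilon$. Running stages on successive safe subgroups gives the required allocation.

**Queries.** For fixed $n$, each round and each call to Split uses boundedly many queries, because $\gamma$ depends only on $k$. By Lemma 5.4, a stage has $O(\log(1/\epsilon))$ rounds in the approximate version, and at most $k^2$ completed rounds in the exact version.

**Cuts.** A stage contributes the $2k$ boundaries of its last state, fewer than $4k$ cuts from Split, and the endpoints of exchanged blocks. A block consists of at most two arcs, so a move contributes at most 12 points. The total is at most $6k$ in the approximate version and at most $12k^2+6k$ in the exact version. Since $k$ at least halves between stages, the stated bounds follow. Lemma 4.3 removes the positivity assumption. ∎

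## 6 Few Intervals and Mixed Goods

Now let a set $M$ of indivisible goods accompany the cake. Following Bei et al. [2021], an allocation is *EFM* if no agent envies a bundle that contains cake, and any envy toward a bundle without cake disappears when some one good is removed from it.

**Theorem 6.1.** *Suppose each agent's value for a set of goods together with an interval is monotone under inclusion and continuous in the endpoints, and that degenerate intervals add nothing. Then there is an EFM allocation in which each agent receives at most one interval.*

*Proof.* For monotone valuations there is an allocation $(M_1,\dots,M_n)$ of $M$ that is envy-free up to one good [Lipton et al., 2004]. For $x\in\Delta$, cut $C$ into consecutive intervals $I_j$ of lengths $x_j$, and put $w_{ij}(x)=u_i(M_j\cup I_j)$. Take $x$ and $\sigma$ from Lemma 2.1(b), and give bundle $\sigma(i)$ to agent $i$.

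No agent envies a bundle with $x_j>0$. Moreover, agent $i$ has value at least $w_{ii}(x)\ge u_i(M_i)$. So her guarantee toward each bundle $M_j$ that received no cake is preserved. ∎

Section 3 allowed the bundles to carry indivisible goods, so it also proves the following.

**Corollary 6.2.** *Suppose valuations are additive and positive on the cake, and $M$ has a partition $(M_1,\dots,M_n)$ with $u_i(M_j)<u_i(C)/n$ for all $i,j$. Then a finite protocol finds an EF, and hence EFM, allocation of $M\cup C$ with at most three intervals per agent.*

## 7 Conclusion and Future Work

A finite protocol cannot always give each agent a single envy-free interval. For positive valuations it can always give each agent three, regardless of the number of agents. Linearly many cuts also suffice for arbitrary additive valuations, and for logarithmic dependence on the error.

We leave three questions open:

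1. Do two intervals per agent suffice for a finite protocol?
2. Can a bounded, or even polynomial, exact protocol use $O(n)$ cuts?
3. Can a finite protocol reach exact EFM with $O(n)$ cuts when the cake is small? Our argument gives some cake to every bundle, and EFM forbids this for a bundle that is envied.
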